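\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
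\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Td}{\mathrm{Td}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Kt}{K^{\mathrm{top}}}
\newcommand{\at}{\alpha^{\mathrm{top}}}
\newcommand{\ad}{\alpha^{\mathrm{dR}}}
\newcommand{\msh}{\mu sh}
\newcommand{\wG}{\widehat{\Gamma}}
\newcommand{\wL}{\widehat{\Lambda}}
\newcommand{\Tv}{\check{T}}

\title{On Maslov data, topological K-theory, and the Gamma class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Katzarkov, Kontsevich and Pantev predicted that the Betti lattice of a Fukaya category is governed by the Gamma class of the symplectic manifold. We prove an integral form of this prediction for the microlocal category of every Weinstein manifold with $c_1=0$. The odd Chern characters, which obstruct polarizations and arboreal skeleta, thereby enter the periods of the category, with odd zeta values as coefficients. We deduce an index theorem for microlocal sheaves of finite rank. We also exhibit a Weinstein pair whose Betti lattice equals the Gamma lattice and involves $\zeta(3)$.
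\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Fix a connected Weinstein manifold $X^{2n}$ of finite type and a trivialization of $\det_\bC TX$. After a Weinstein homotopy we may assume that $X$ is real analytic with subanalytic skeleton \cite[\S7]{GPS}. The trivialization supplies integer Maslov data, and hence a microlocal category \cite{NS}. We use complex coefficients and write $\cW(X)$ for its compact objects. In the polarizable case this is a model for the wrapped Fukaya category \cite{GPS}. With $u$ a variable of cohomological degree $2$, three lattices are attached to $X$:

\begin{enumerate}
\item The classical lattice $\ch\, K^*(X)\subset H^*(X;\bC)[u^{\pm1}]$. \label{L1}
\item The Gamma lattice $\wG_X\cdot \ch\, K^*(X)\subset H^*(X;\bC)[u^{\pm1}]$. \label{L2}
\item The categorical lattice $\ch\, \Kt_*(\cW(X))\subset HP_*(\cW(X))$. \label{L3}
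\end{enumerate}

In (\ref{L1}) the Chern character is normalized so that on $K^0(X)$ it is $\sum_j(\pm 2\pi i/u)^j\ch_j$. The sign does not affect the lattice.

In (\ref{L2}) the Gamma class is defined from the Chern roots $\lambda_i$ of $TX$. Since $c_1(X)=0$, it is
\begin{equation}\label{eq:gamma}
\wG_X=\prod_i\Gamma(1+\lambda_i/u)=\exp\Big(\sum_{j\ge2}(-1)^j(j-1)!\,\zeta(j)\,\ch_j(X)\,u^{-j}\Big).
\end{equation}

In (\ref{L3}), $\Kt$ is Blanc's topological $K$-theory of a $\bC$-linear category, and $\ch$ is his Chern character to periodic cyclic homology \cite{Bl}. Here $u$ is the generator of $HC^-_{-2}(\bC)$, whose sign is a convention fixed in Section \ref{sec:period}. This lattice depends on nothing but the category.

The prediction of \cite{KKP} is that (\ref{L3}) corresponds to (\ref{L2}), rather than to (\ref{L1}). Our main result is the following form of it.

\begin{theorem}\label{thm:main}
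There are maps $\at:K^*(X)\to \Kt_{n-*}(\cW(X))$ and $\ad:H^*(X;\bC)[u]\to HC^-_{n-*}(\cW(X))$, linear over $\pi_*KU$ and $\bC[u]$ respectively, such that the diagram
\[
\xymatrix{
K^*(X)\ar[r]^-{\at}\ar[d]_{\wG_X\cdot\ch} & \Kt_{n-*}(\cW(X))\ar[d]^{\ch}\\
H^*(X;\bC)[u^{\pm1}]\ar[r]^-{\ad} & HP_{n-*}(\cW(X))
}
\]
commutes. Up to sign, $\ad$ takes the class in $H^n(X)$ dual to a smooth Lagrangian point of the skeleton to the Chern character of the object corepresenting the microstalk there.
\end{theorem}

The map $\ad$ is characterized without reference to topological $K$-theory or to the Gamma class. For each invariant $E$ under consideration we study \emph{local classes}. A local class assigns to each isotropic set, in each stabilization of $X$, a section of the sheafified $E$-theory of its microsheaves, compatibly with inclusion and stabilization (Definition \ref{def:tau}). We show that local classes form a local system $\tau^E$ of rank one. For $E=HC^-$ it has a generator $e$, unique up to sign, which is the fundamental class on smooth Lagrangians. The map $\ad$ is multiplication by $e$. For a cotangent bundle it is the inclusion of constant loops.

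Theorem \ref{thm:main} follows from a sharper statement.

\begin{theorem}\label{thm:local}
The local system $\tau^{\Kt}$ has a generator $t$ with $\ch(t)=\wG_X\cdot e$. Hence the Chern characters of local classes in topological $K$-theory are precisely the products of $e$ with elements of the Gamma lattice.
\end{theorem}

Both theorems also hold for Weinstein pairs, with compactly supported cohomology of the relative skeleton in place of $H^*(X)$. The horizontal maps cannot always be isomorphisms, since $\cW(X)$ may vanish. When they are, (\ref{L2}) and (\ref{L3}) are equal, and this happens in cases where odd zeta values matter.

\begin{example}\label{ex:zeta}
There is a Weinstein pair of dimension $22$ for which both horizontal maps are isomorphisms, and on whose cohomology $\ch_3$ acts nontrivially. Its categorical lattice is the Gamma lattice, which does not even have the same real span as the classical one.
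\end{example}

We next relate these results to the geometry of skeleta. \'Alvarez-Gavela, Large and Ward \cite{AGLW} show that if $c_1(X)=0$ and $X$ has an arboreal skeleton, then its odd Chern classes vanish after inverting $2$. The same holds if $X$ is polarizable. Now the even terms of \eqref{eq:gamma} exponentiate to $\sqrt{\Td(X)}$, rescaled by powers of $2\pi i/u$, while the odd terms are imaginary in that normalization. So (\ref{L1}) and (\ref{L2}) have the same rational span exactly when the odd Chern classes are torsion. The difference between these two lattices is therefore the rational obstruction of \cite{AGLW}, and Theorem \ref{thm:main} places it among the periods of $\cW(X)$.

This constrains the objects of the category. A microsheaf of finite rank is a $\bC$-linear exact functor $F:\cW(X)\to\Perf(\bC)$. The Euler characteristics of its microstalks form its characteristic cycle $[F]\in H_n(X;\bZ)$.

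\begin{corollary}\label{cor:index}
For every microsheaf $F$ of finite rank:
\begin{enumerate}
\item $\ch_{2k+1}(X)\cap[F]=0$ in $H_*(X;\bQ)$ for all $k$;
\item $\langle\sqrt{\Td(X)}\,\ch(v),[F]\rangle\in\bZ$ for all $v\in K^n(X)$, where $\ch$ is the usual rational Chern character.
\end{enumerate}
\end{corollary}

For a smooth spin Lagrangian, the first statement is elementary and the second is the integrality of the twisted $\widehat A$-genus.

\begin{example}
In \cite[Remark 4.11]{AGLW} there is a flexible Weinstein $12$-manifold $Y\simeq S^6$ with spherical Maslov data and $c_3(Y)\ne0$. By Corollary \ref{cor:index}, for \emph{every} Weinstein structure in its almost complex class, all microsheaves of finite rank have zero characteristic cycle. This fails for $T^*S^6$, which has the same homotopy type and also has spherical Maslov data.
\end{example}

\begin{remark}
All our statements concern the microlocal category. We do not identify $\ad$ with a Floer-theoretic map, and we prove nothing about closed symplectic manifolds, for which the prediction of \cite{KKP} was originally made.
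\end{remark}

\begin{question}
When $c_1(X)\neq0$, is there a version for $2$-periodic microsheaves which accounts for Euler's constant in $\wG_X$?
\end{question}

\subsection{The Gamma class}

The Gamma class was first seen in the periods of mirror varieties \cite{Li,Ho}. Iritani \cite{Ir} and Katzarkov, Kontsevich and Pantev \cite{KKP} used it to define a lattice in quantum cohomology. The latter authors proposed that such a lattice should come from a topological $K$-theory of categories, which Blanc later constructed. The evidence known to us passes through a mirror of the manifold in question. Iritani computes periods of toric mirrors, and Abouzaid, Ganatra, Iritani and Sheridan \cite{AGIS} obtain zeta values from local contributions of pairs of pants to periods. On the de Rham side, Ganatra and Sheridan \cite{GS} show that the cyclic open--closed map respects variations of semi-infinite Hodge structure, which do not include a lattice. Our theorem requires no mirror of $X$.

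Here is the idea of the proof. Maslov data trivialize a twisting of the sheaf of categories on the skeleton. A secondary twisting $\tau^E$ survives in the invariants of these categories. We define it by a limit over all isotropic sets, which makes it canonical, and compute the limit by capping off each isotropic set with a smooth Legendrian. It then follows that $\tau^E$ is a characteristic class of $TX$. By the splitting principle it suffices to evaluate it on bundles of cones over the Clifford torus. Nadler \cite{N1} identified the microsheaves on this cone with coherent sheaves on a pair of pants. The period of $\tau^E$ becomes Dirichlet's Beta integral, and this is where the Gamma function enters.

Local classes have several antecedents. In degree zero they are Kashiwara's characteristic cycle \cite[Ch.~IX]{KS} and Lazarev's map $H^n(X)\to K_0$ \cite{La}. Beilinson \cite{Be} proposed refining the characteristic cycle to $K$-theory spectra. Classes in negative cyclic homology underlie the Calabi--Yau structures of \cite{ST,KL}. Odd zeta values occur in higher torsion \cite{Ig}, including that of Legendrians \cite{AIS}, and Morava \cite{Mo} suggested a link between the Gamma genus and the $K$-theory of the sphere. Finally, Ward \cite{Wa} detects a nonzero spherical Maslov obstruction in an integer Fukaya category. That is a torsion phenomenon, while the one found here persists when spherical Maslov data exist.

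\subsection{Structure of the article}

Section \ref{sec:local} constructs $\tau^E$ and shows that it depends only on the stable tangent bundle. Section \ref{sec:gamma} computes its periods and proves Theorems \ref{thm:main} and \ref{thm:local}. Section \ref{sec:app} contains Corollary \ref{cor:index} and Example \ref{ex:zeta}.

\section{Local classes}\label{sec:local}

\subsection{Definitions}

Let $V^{2n+1}$ be a real analytic manifold with an analytic contact form $\alpha$ and an \emph{$SU$-structure}, that is, a trivialization of $\det_\bC(\ker\alpha)$. Since $BSU$ is $3$-connected and $B^2\Pic(\bZ)$ has no homotopy above degree $3$, an $SU$-structure determines Maslov data. We write $V_N=V\times T^*\bR^N$, with contact form $\alpha-\sigma\,ds$. An \emph{isotropic set} is a closed subanalytic isotropic subset. An isotropic set $\Lambda\subset V$ carries the sheaf of categories $\msh_\Lambda$ of complex microsheaves supported on it. We use the following facts, for which see \cite{NS}, \cite[\S3]{N2} and \cite{LNS}.

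\begin{enumerate}
\item[(M1)] Microsheaves are natural for open contact embeddings preserving the $SU$-structure. On contractible open subsets of cosphere bundles they are those of \cite{KS}. The same holds locally for conic subsets of $T^*M$, placed at height zero in $J^1M$. On a smooth Legendrian with a framing that induces the $SU$-structure, they are local systems.
\item[(M2)] There are equivalences $\msh_{\Lambda\times\bR}\simeq\pr^*\msh_\Lambda$ for $\Lambda\times \bR\subset V_1$, compatible with inclusions of isotropic sets and with open embeddings.
\item[(M3)] The sheaf $\msh_\Lambda$ is constructible and its sections are compactly generated. Restriction functors and the inclusions $\msh_\Lambda\subset\msh_{\Lambda'}$ preserve limits and colimits.
\end{enumerate}

Let $\cW_\Lambda(U)$ denote the compact objects of $\msh_\Lambda(U)$. By passing to left adjoints in (M3), it is a cosheaf in $U$ and is contravariant in $\Lambda$. If $\Lambda$ is the skeleton of $X$ and $V=X\times\bR$, then $\cW(X)=\cW_\Lambda(V)$.

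Throughout, $E$ is one of $K$, $\Kt$, $HC^-$, $HP$, regarded as a functor from small $\bC$-linear stable categories to modules over $R=E(\bC)$. In this section we use only that $E$ takes exact sequences of categories to fibre sequences. We write $\bH$ and $\bH_c$ for the spectra of sections and of compactly supported sections of a sheaf.

The precosheaf $U\mapsto E(\cW_\Lambda(U))$ has a constructible cosheafification. Indeed, choose a triangulation adapted to $\msh_\Lambda$. The values on open stars define a constructible cosheaf. It agrees with the precosheaf on the stars of all iterated barycentric subdivisions, and these form a basis. A cosheaf on a manifold is left Kan extended from any basis, which gives the universal property. Recall also that $\bH_c$ identifies sheaves with cosheaves \cite[Theorem 5.5.5.1]{Lu}.

\begin{definition}
Let $\cE_\Lambda$ be the sheaf on $V$, supported on $\Lambda$, such that $U\mapsto\bH_c(U;\cE_\Lambda)[n]$ is this cosheafification. It comes with maps
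\begin{equation}\label{eq:assembly}
\bH_c(U;\cE_\Lambda)[n]\longrightarrow E(\cW_\Lambda(U)),
\end{equation}
which are equivalences on small stars.
\end{definition}

An inclusion $\Lambda\subset\Lambda'$ induces $\cE_{\Lambda'}\to\cE_\Lambda$, which is the identity on open sets where $\Lambda=\Lambda'$. The shift by $n$ is chosen so that $\cE_{\Lambda\times\bR}\simeq\pr^*\cE_\Lambda$. Near a smooth Legendrian point, $\cE_\Lambda$ is locally constant along $\Lambda$ with stalk $R$.

\subsection{Capping off isotropic sets}

We use coordinates $(x,y,z)$ on $J^1\bR^m$, with contact form $dz-y\,dx$ and front projection $\pi(x,y,z)=(x,z)$. We say that $\Lambda$ has \emph{finite front} if $\pi|_\Lambda$ has finite fibres.

\begin{lemma}\label{lem:finite}
Let $\Lambda\subset J^1\bR^m$ be a compact isotropic set. There are analytic diffeomorphisms $\varphi$ preserving the contact form, arbitrarily close to the identity on compact sets, such that $\varphi(\Lambda)$ has finite front.
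\end{lemma}

\begin{proof}
For a polynomial $f$ of degree at most $2(m+2)$, the map
\[
\varphi_f(x,y,z)=\big(x+\nabla f(y),\ y,\ z+y\cdot\nabla f(y)-f(y)\big)
\]
preserves the contact form. Suppose that $m+2$ distinct points of $\Lambda$ have the same image under $\pi\varphi_f$. Their $y$-coordinates are distinct, because $\varphi_f$ acts by a translation on each level of $y$. The $1$-jets of $f$ at these $m+2$ values of $y$ can be prescribed freely, so for a given tuple such $f$ form an affine subspace of codimension $(m+1)^2$. The tuples form a subanalytic set of dimension at most $m(m+2)<(m+1)^2$. Hence for generic $f$ there is no such tuple.
\end{proof}

\begin{lemma}\label{lem:cone}
Let $\Lambda\subset S^*M$ be a compact isotropic set with finite front, and let $\wL\subset T^*M$ be the union of the zero section and the cone on $\Lambda$. Then $\cE_{\wL}|_M\to\cE_M$ is an equivalence.
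\end{lemma}

\begin{proof}
Fix $x\in M$. We recall why microlocalization
\[
\mu:\msh_{\wL,x}\longrightarrow\prod_{p\in\Lambda\cap\pi^{-1}(x)}\msh_{\Lambda,p}
\]
is the quotient by the constant sheaves; compare \cite[\S3]{N2}. The points $p$ are isolated in their fibre, so $\mu$ is essentially surjective by the refined cut-off lemma \cite[Proposition 5.2.3]{KS}. Every germ $G$ differs by a constant sheaf from one with $G_x=0$, that is, from one right orthogonal to the constant sheaves. For such $G$, Sato's triangle identifies $\mathcal{H}om(F,G)_x$ with $\bigoplus_p\mu hom(F,G)_p$, since its remaining term is a space of maps into $G_x$. This proves the claim.

Taking left adjoints and compact objects gives an exact sequence of categories
\[
\textstyle\bigoplus_p\cW_{\Lambda,p}\longrightarrow\cW_{\wL,x}\longrightarrow\cW_{M,x}.
\]
Let $j$ be the inclusion of $\wL\setminus M$. For a small neighbourhood $O$ of $x$ in $\wL$, the set $O\setminus M$ is a disjoint union, over $p$, of products of an interval with a small neighbourhood of $p$ in $\Lambda$. So applying $E$ to the exact sequence shows that $j_!j^*\cE_{\wL}\to\cE_{\wL}\to\cE_M$ is a fibre sequence on costalks at $x$. It is clearly one away from $M$. Costalks detect equivalences of constructible sheaves, and the lemma follows.
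\end{proof}

\begin{lemma}\label{lem:cap}
Let $Q=Q_x\times Q_y\times Q_z\subset J^1\bR^m$ be a compact box with $0\in Q_y$, and let $\Lambda\subset\operatorname{Int}Q$ be a compact isotropic set with finite front. There is a compact isotropic set $\overline Z\subset Q\times T^*\bR$ with a relatively open subset $Z$ such that:
\begin{enumerate}
\item over $|s|<1$, both $Z$ and $\overline Z$ coincide with $\Lambda\times\bR$;
\item for any closed subanalytic Legendrian disk $D\subset\Lambda$ and any interior point $p\in D$, the composition
\[
\bH(Z;\cE_{\overline Z})\to\bH(\Lambda\times(-1,1);\cE_{\Lambda\times\bR})\simeq\bH(\Lambda;\cE_\Lambda)\to(\cE_D)_p
\]
is an equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M=\operatorname{Int}(Q_x\times Q_z)$, and choose $c$ with $z+c>1$ on $Q$. In coordinates $(x,y,z;s,\sigma)$, let $Z$ be the union of
\begin{align*}
Z_1&=\{(x,0,z;\ z+c,\ 1):(x,z)\in M\},\\
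Z_2&=\{(x,ry,z;\ z+c,\ 1-r):(x,y,z)\in\Lambda,\ 0\le r\le1\},\\
Z_3&=\{(x,y,z;\ s,\ 0):(x,y,z)\in\Lambda,\ -2<s\le z+c\}.
\end{align*}
The form $dz-y\,dx-\sigma\,ds$ vanishes on each piece. The set $Z$ is open in its closure $\overline Z$, and (1) holds. Topologically $Z$ is the open mapping cylinder $M\cup_\pi(\Lambda\times[0,\infty))$, with $M=Z_1$.

We claim that $\msh_Z$ is locally constant along the open rays of this cylinder. Replace the base coordinate $s$ by $w=z-s+c$. Then $Z_3$ is an open part of $\Lambda\times\{w\ge0\}$, and $Z_2$ consists of the covectors $r(dz-y\,dx)+(1-r)\,dw$ over $w=0$. Where $r<1$, the set $Z_1\cup Z_2$ is thus the conic set $\wL$, placed at height zero in $J^1M$, and the claim holds by conicity. In the interior of $Z_3$ it holds by (M2).

Near $r=1$, the set $Z$ is the product of $\Lambda$ with a right-angled corner in $T^*\bR$. A rotation of $T^*\bR$, which lifts to a contactomorphism, turns the corner into the graph of $dg$ for $g(w)=\pm w|w|/2$. The resulting set is the image of $\Lambda\times\bR$ under the lift of the $C^1$ diffeomorphism $z\mapsto z+g(w)$ of the base. Microsupports are invariant under $C^1$ diffeomorphisms \cite[Proposition 5.1.1]{KS}, so (M2) applies here too. This proves the claim.

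It follows that $\cE_{\overline Z}$ is pulled back from $\Lambda$ on $Z\setminus M$. The extension by zero of such a sheaf to $Z$ has no cohomology. Together with Lemma \ref{lem:cone}, this gives
\[
\bH(Z;\cE_{\overline Z})\simeq\bH(M;\cE_{\overline Z}|_M)\simeq\bH(M;\cE_M)\simeq R .
\]
This equivalence is natural for inclusions of isotropic sets, so in proving (2) we may take $\Lambda=D$. The map in (2) then factors through the sections of a local system on $\operatorname{Int}D$, so we may move $p$ and shrink $D$. A finite smooth map is somewhere an immersion, so we may assume that $\pi|_D$ is an embedding.

Near $\pi(p)$ the set $Z$ is now the product of a tripod with $\bR^m$. The local category is that of the $A_2$ quiver, and the two legs in $M$ give a full exceptional collection. Hence $\bH_c$ of these two open legs maps isomorphically to $\bH_c$ of the tripod. So $\bH_c$ of the third leg, with its vertex included, vanishes. This says that the stalk at the vertex maps isomorphically to the stalk on the third leg, which proves (2).
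\end{proof}

\subsection{The local system of local classes}

Let $I$ be the set of pairs $(N,\Lambda)$ with $\Lambda\subset V_N$ a compact isotropic set. Put $(N,\Lambda)\le(N',\Lambda')$ if $N\le N'$ and $\Lambda\times[-1,1]^{N'-N}\subset\Lambda'$. This poset is directed. To $i=(N,\Lambda)$ assign the sheaf $S_i=\pr_*\cE_\Lambda$ on $V$.

For fixed $N$ the $S_i$ form an inverse system. Restriction to $|s|<1$ and (M2) give maps $S_{(N+1,\Lambda\times[-1,1])}\to S_{(N,\Lambda)}$, natural in $\Lambda$. Since $I$ is the Grothendieck construction of the sequence of posets with fixed $N$, these data define an inverse system on $I$.

\begin{definition}\label{def:tau}
The sheaf of \emph{local classes} is $\tau_V^E=\lim_{i\in I}S_i$. We omit $E$ or $V$ when they are understood.
\end{definition}

For compact $\Lambda\subset V$ there is a projection $a_\Lambda:\tau\to\cE_\Lambda$. For noncompact $\Lambda$ we define $a_\Lambda$ by exhausting $\Lambda$ with compact isotropic sets. Everything is natural in $E$.

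\begin{theorem}\label{thm:tau}
The sheaf $\tau$ is locally constant with stalk $R$. The map $a_\Lambda$ is an equivalence on stalks at smooth Legendrian points of $\Lambda$.
\end{theorem}

\begin{proof}
Let $U\subset V$ be a relatively compact open box, centred at the origin of an analytic chart in which $\alpha=dz-y\,dx$. Let $p\in U$ be an interior point of a closed subanalytic Legendrian disk $D_0$. We will show that $\tau(U)\to(\cE_{D_0})_p$ is an equivalence. This suffices: boxes form a basis and every point lies on such a disk, so restriction between any two nested boxes is then an equivalence.

Exhaust $U$ by concentric boxes $p\in U_1\Subset U_2\Subset\cdots$. For $i\ge(0,D_0)$ let $F_{i,j}$ be the fibre of $S_i(U_j)\to(\cE_{D_0})_p$. We must show that $\lim_{i,j}F_{i,j}=0$. A directed inverse system has zero limit if each term receives a nullhomotopic transition map. So it is enough to find, for each $i=(N,\Lambda)$ and $j$, an index $i'\ge i$ such that $F_{i',j+1}\to F_{i,j}$ is nullhomotopic.

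Put $\Lambda_1=\Lambda\cap(\overline U_j\times T^*\bR^N)$. Choose a compact box $Q\subset U_{j+1}\times T^*\bR^N$, with $0\in Q_y$, which contains $\Lambda_1$ in its interior. By Lemma \ref{lem:finite}, after a small change of chart preserving the contact form, these inclusions still hold and $\Lambda_1$ has finite front. Let $Z\subset\overline Z$ be given by Lemma \ref{lem:cap} for $\Lambda_1$, and set
\[
i'=\big(N+1,\ (\Lambda\times[-1,1])\cup\overline Z\big).
\]
Over $U_j$ and $|s|<1$, this isotropic set coincides with both $Z$ and $\Lambda\times\bR$. Since $\overline Z$ lies over $U_{j+1}$, the transition map factors as
\[
S_{i'}(U_{j+1})\longrightarrow\bH(Z;\cE_{\overline Z})\longrightarrow S_i(U_j).
\]
Apply Lemma \ref{lem:cap}(2) to a small disk around $(p,0)$ in $D_0\times[-1,1]^N$. It shows that the middle term maps isomorphically to $(\cE_{D_0})_p$. Hence $F_{i',j+1}\to F_{i,j}$ factors through zero.
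\end{proof}

\subsection{Dependence on the tangent bundle}

For an analytic exact symplectic manifold $(X,\lambda)$ with an $SU$-structure, write $\tau_X$ for the local system associated with its contactization $X\times\bR$. The next argument is a version of the embedding trick of \cite{Sh}.

\begin{proposition}\label{prop:natural}
Let $f:X'\to X$ be a continuous map between two such manifolds, covered by a stable isomorphism $TX'\simeq f^*TX$ of $SU$-bundles. Then $\tau_{X'}\simeq f^*\tau_X$, naturally in $E$.
\end{proposition}

\begin{proof}
An open analytic embedding $V'\subset V$ preserving the contact forms and $SU$-structures gives an inclusion of index posets, and hence a map $\tau_V|_{V'}\to\tau_{V'}$. It is an equivalence by Theorem \ref{thm:tau}, since every point lies on a Legendrian disk. Next, the indices with $N\ge1$ are cofinal, so $\pr_*\tau_{V_1}\simeq\tau_V$. As $\tau_{V_1}$ is locally constant, $\tau_{V_1}\simeq\pr^*\tau_V$.

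We may take $f$ to be analytic. Choose an analytic embedding $h:X'\to\bR^r$ and write $\lambda'-f^*\lambda=-\sum k_i\,dh_i$ with $k_i$ analytic. Then $(f,h,k):X'\to X\times T^*\bR^r$ is an embedding preserving the primitives. If $r$ is large, its symplectic normal bundle has a trivialization inducing the given stable isomorphism.

The symplectic neighbourhood theorem, whose proof preserves analyticity, extends this embedding to an open symplectic embedding of a tubular neighbourhood of $X'\subset X'\times T^*\bR^{r'}$. The extension is exact because the neighbourhood retracts to $X'$. It therefore lifts to an embedding of contactizations preserving the contact forms. Now apply the first paragraph.
\end{proof}

\section{The Gamma class}\label{sec:gamma}

\subsection{Models and generators}\label{sec:models}

We use the following facts from \cite{Bl}; see \cite{AH} and \cite{TV} for the multiplicative structures.

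\begin{enumerate}
\item[(K1)] We have $\Kt(\bC)=KU$. The compositions $K\to\Kt\xrightarrow{\ch}HP$ and $K\to HC^-\to HP$ agree, as transformations of lax symmetric monoidal functors.
\item[(K2)] For smooth affine $Y$ there are natural equivalences of commutative ring spectra
\[
\Kt(Y)\simeq KU^{Y(\bC)},\qquad HC^-(Y)\simeq(\Omega^*(Y)[u],ud),\qquad HP(Y)\simeq HP(\bC)^{Y(\bC)}.
\]
The last is the de Rham isomorphism, under which a $p$-form $\eta$ corresponds to $u^{-p}\eta$. The Chern character is induced by the map $KU\to HP(\bC)$ sending the Bott class $\beta$ to $\pm2\pi i/u$. A unit $x$ has class $\pm d\log x$ in $HC^-_1(Y)$.
\end{enumerate}

Let $G$ be $SU(m)$ or its diagonal torus $T$, where $m\ge3$. Let $B$ be a connected parallelized analytic manifold of finite homotopy type, and $P\to B$ an analytic principal $G$-bundle. Give $\bC^m$ its radial Liouville form, and let
\[
X_P=(T^*P\times\bC^m)/\!/G
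\]
be the symplectic reduction at zero. A section of $P$ over $U\subset B$ identifies the part of $X_P$ over $U$ with $T^*U\times\bC^m$. The manifold $X_P$ retracts onto $B$, and its tangent bundle is stably the $SU$-bundle $P\times_G\bC^m$.

The space $BSU(m)$ has a CW model with cells only in even dimensions and with no $2$-cells. If $B$ is a Euclidean regular neighbourhood of one of its skeleta and $P$ is the universal bundle, we call $X_P$ a \emph{universal model}. By Proposition \ref{prop:natural}, every $\tau_X$ is pulled back from a universal model, and $m$ may be any sufficiently large integer.

Universal models are simply connected. So the local system $\pi_0\tau_X^K$, whose stalk is $K_0(\bC)=\bZ$, is trivial. Choose a generator and take its image in $\pi_0\tau_X^{HC^-}$. Since $HC^-(\bC)=\bC[u]$ has no positive homotopy groups, this image lifts uniquely to a section of $\tau_X^{HC^-}$.

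\begin{definition}
We write $e$ for this section, and for its image in $\tau_X^{HP}$.
\end{definition}

The section $e$ generates both local systems, and for connected $X$ it is unique up to sign. On a smooth Legendrian, $a_\Lambda(e)$ is locally plus or minus the fundamental class. At any one point, $e$ is the Chern character of a generator of the stalk of $\tau^{\Kt}$, by (K1).

\subsection{Bundles of cones over the Clifford torus}\label{sec:HL}

In this subsection and the next, $G=T$. Then $P\times_T\bC^m$ is a sum of line bundles whose Chern classes $\lambda_1,\dots,\lambda_m$ add up to zero. Let $\Tv=\operatorname{Spec}\bC[\pi_1T]$. It has coordinates $x_1,\dots,x_{m-1}$, where $x_i$ is the loop which rotates the $i$-th coordinate of $\bC^m$ positively and the last one negatively. These loops are dual to $\lambda_1,\dots,\lambda_{m-1}$. Consider the Lagrangian cone
\[
L=\{|z_1|=\dots=|z_m|,\ z_1\cdots z_m\ge0\}\subset\bC^m,\qquad L^\times=L\setminus0\simeq T\times(0,\infty).
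\]

\begin{theorem}[Nadler; {\cite[Theorem 1.1 and its corollary for wrapped microlocal sheaves]{N1}}]\label{thm:nadler}
The functor $\cW_L(L^\times)\to\cW_L(L)$ is equivalent to restriction $\Perf(\Tv)\to\Perf(\Pi)$, where
\[
\Pi=\{\kappa_1x_1+\dots+\kappa_{m-1}x_{m-1}=1\}\subset\Tv
\]
for some nonzero constants $\kappa_i$.
\end{theorem}

The cone $L$ is $T$-invariant and lies in the zero level of the moment map. It therefore defines an isotropic set $\Lambda=P\times_TL\subset X_P$, which is $U\times L$ over a ball $U\subset B$. Its vertices form a copy of $B$, with complement $\Lambda^\times=P\times(0,\infty)$. By (M2), the categories $\cW_\Lambda(\Lambda^\times_U)$ and $\cW_\Lambda(\Lambda_U)$ form local systems $\cD$ and $\cC$ on $B$, with a functor $\cD\to\cC$.

The torus $T=B\pi_1T$ maps to $B\cO(\Tv)^\times$, and hence to $\Pic(\Tv)$. It thus acts by tensor product on $\Perf(Y)$ for every $Y$ over $\Tv$. We write $(-)^P$ for the local system on $B$ associated with such an action.

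\begin{lemma}\label{lem:family}
The functor $\cD\to\cC$ is equivalent to $\Perf(\Tv)^P\to\Perf(\Pi)^P$.
\end{lemma}

\begin{proof}
The manifold $\Lambda^\times$ is framed by the framing of $B$, the $T$-action and the radial direction. The form $dz_1\wedge\dots\wedge dz_m$ has constant phase on $L^\times$, so this framing induces the $SU$-structure. By (M1), microsheaves on $\Lambda^\times$ are local systems. Thus $\cD$ is associated with the translation action of $T$ on local systems on $T$. Convolution corresponds to tensor product on $\Tv$, so this is the action above.

For a hypersurface $\Pi\subset\Tv$, consider the automorphisms of $\Perf(\Pi)$ under $\Perf(\Tv)$. They are the automorphisms of the associative algebra $\cO(\Pi)$ under $\cO(\Tv)$, because the structure sheaves generate. Both algebras are discrete and the map between them is surjective, so this space is contractible. Hence the functors out of the fibres of $\cD$ which are equivalent to restriction to a hypersurface form a covering space of $B$. The two functors in the statement are sections of it. By Theorem \ref{thm:nadler} they agree at one point, so they agree everywhere.
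\end{proof}

Let $n=\dim B+m$, and let $E(\Tv,\Pi)$ be the fibre of $E(\Tv)\to E(\Pi)$. The maps $a_\Lambda$ and \eqref{eq:assembly} give commutative squares
\begin{equation}\label{eq:square}
\vcenter{\xymatrix{
\bH_c(\Lambda_U^\times;\tau)[n]\ar[r]\ar[d] & \bH_c(\Lambda_U;\tau)[n]\ar[d]\\
E(\cD(U))\ar[r] & E(\cC(U)),
}}
\end{equation}
natural in the ball $U$ and in $E$. The cofibre of the top row is $\bH_c(U;\tau)[n]$, which the framing of $B$ identifies with $\tau(U)[m]$. Taking fibres of the rows, we obtain a map of local systems on $B$,
\[
\theta:\tau[m-1]\longrightarrow E(\Tv,\Pi)^P .
\]

\begin{lemma}\label{lem:omega}
For $E=HC^-$, the value of $\theta(e)$ at a point of $B$ is $\pm\omega$, where $\omega=d\log x_1\wedge\dots\wedge d\log x_{m-1}$.
\end{lemma}

\begin{proof}
Since $\dim\Pi=m-2$, we have $\pi_{m-1}HC^-(\Tv,\Pi)=HC^-_{m-1}(\Tv)=\Omega^{m-1}(\Tv)$. So we may compute in the left column of \eqref{eq:square}. By Theorem \ref{thm:tau}, that column is the assembly map $T_+\otimes HC^-(\bC)\to HC^-(\bC[\pi_1T])$. The class coming from the vertex is the constant section $e$ over the link $T$, which is $\pm[T]$. Assembly is multiplicative and takes the loop $x_i$ to the class of the unit $x_i$. Hence it takes $[T]$ to $\pm\omega$.
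\end{proof}

\subsection{A period integral}\label{sec:period}

Let $\bC^{m-1}\to\Tv(\bC)$ be the universal cover, with coordinates $\log x_i$, and let $\widetilde\Pi$ be the preimage of $\Pi$. Write $\square=[0,1]^{m-1}$.

\begin{lemma}\label{lem:beta}
There are a map $c:(\square,\partial\square)\to(\bC^{m-1},\widetilde\Pi)$ and a complex linear form $\ell$ such that, with $s_m=-s_1-\dots-s_{m-1}$,
\[
J(s):=\int_c x_1^{s_1}\cdots x_{m-1}^{s_{m-1}}\,\omega=(2\pi i)^{m-1}\,\exp(\ell(s))\prod_{i=1}^m\frac{1}{\Gamma(1-s_i)} .
\]
\end{lemma}

\begin{proof}
Rescaling the $x_i$ changes only $\ell$, so assume that $\kappa_i=1$. Let $\gamma$ be the loop which runs along the real axis from $1$ to a small $\varepsilon>0$, goes once around the origin, and returns to $1$. Put $S=\sum x_i$. Let $0\le\chi\le1$ be a smooth function of $\operatorname{Re}S$ which equals $0$ below $1/4$ and $1$ above $1/2$. Set
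\[
\rho=1-\chi+\chi S,\qquad \psi(x)=x/\rho(x).
\]
Note that $\operatorname{Re}\rho>0$. On the boundary of $\gamma^{m-1}$ some $x_i$ equals $1$, so $\operatorname{Re}S\ge1/2$ and $\psi(x)\in\Pi$. Let $c$ be the lift of $\psi\circ\gamma^{m-1}$ whose logarithms are real at the initial corner.

The integrand is closed and vanishes on $\widetilde\Pi$. So $J$ is independent of $\varepsilon$, and it is entire in $s$. Suppose that $\operatorname{Re}s_i>0$ for $i<m$ and let $\varepsilon\to0$. The circles contribute nothing in the limit. The segments contribute $\prod_{i<m}(\exp(2\pi is_i)-1)$ times the integral over $\psi([0,1]^{m-1})$. Now $\psi$ maps the cube to the simplex $\{x_i\ge0,\ S\le1\}$, boundary to boundary. It has degree one, since points near the origin have only themselves as preimages. Dirichlet's integral over the simplex gives
\[
J(s)=\prod_{i<m}\big(\exp(2\pi is_i)-1\big)\cdot\frac{\prod_{i<m}\Gamma(s_i)}{\Gamma(1-s_m)} .
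\]
The reflection formula reads $(\exp(2\pi is)-1)\Gamma(s)=2\pi i\exp(\pi is)/\Gamma(1-s)$, which completes the proof.
\end{proof}

\begin{proposition}\label{prop:torus}
There is a sign $\epsilon$, depending at most on $m$, such that on every $X_P$ with $G=T$ the local system $\tau^{\Kt}$ has a generator $t$ with
\[
\ch(t)=\exp(-\ell(s))\prod_{i=1}^m\Gamma(1-s_i)\cdot e,\qquad s_i=\epsilon\lambda_i/u .
\]
\end{proposition}

\begin{proof}
We first use $c$ to define a functional on $E(\Tv,\Pi)^P$, for $E=\Kt$ and $E=HP$. The action of $T$ comes from a map of commutative ring spectra $\Sigma^\infty_+T\to K(\Tv)$. Let $\cL=K(\Tv)^P$, a local system of invertible $K(\Tv)$-modules. Then
\[
E(\Tv,\Pi)^P=\cL\otimes_{K(\Tv)}E(\Tv,\Pi).
\]
The torus acts trivially at the point $1\in\Tv$, so $\cL$ is trivialized after base change to that point. The ring $R^{\bC^{m-1}}$ is equivalent to $R$ by evaluation at the origin, so $\cL$ is also trivialized after base change to $R^{\bC^{m-1}}$. Using (K2), pullback by $c$ therefore gives maps of local systems
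\[
\Phi:E(\Tv,\Pi)^P\longrightarrow R^{(\square,\partial\square)}=R[1-m],
\]
with constant target. They commute with $\ch$.

Next we compute $\Phi\theta(e)$ with differential forms. The commutative algebra $\bC\otimes\Sigma^\infty_+T$ is free on $H_1(T)$, placed in degree one. So its augmented map to $HC^-(\Tv)$ is determined up to homotopy by the images $\pm d\log x_i$ of the generators. Represent the $\lambda_i$ by closed $2$-forms on $B$. Then the sections of $HC^-(\Tv,\Pi)^P$ are computed by smooth forms on $B$ with values in the elements of $\Omega^*(\Tv)[u]$ that vanish on $\Pi$, with differential
\[
d_B+ud+\epsilon\sum_{i<m}\lambda_i\,d\log x_i .
\]
Here $\epsilon$ collects the sign conventions. On the universal cover, and with $u$ inverted, multiplication by $\prod x_i^{s_i}$ takes this differential to $d_B+ud$. The multiplier equals $1$ at the origin, so this is the trivialization used to define $\Phi$.

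The constant section $\omega$ is closed, because it is a form of top degree on $\Tv$. The spectrum $HC^-(\Tv,\Pi)$ has no homotopy above degree $m-1$, so a section of that degree is determined by its value at one point. By Lemma \ref{lem:omega}, $\theta(e)=\pm\omega$. Consequently
\[
\Phi\theta(e)=\pm u^{1-m}J(s),
\]
where $J$ is expanded as a power series in the nilpotent classes $s_i$.

At a point of $B$ this is $\pm(2\pi i/u)^{m-1}=\pm\ch(\beta^{m-1})$, and there $e$ is the Chern character of a generator. Since $\ch$ is injective on $\pi_*KU$, the map $\Phi\theta$ is an equivalence for $E=\Kt$. Let $t$ be the preimage of $\pm\beta^{m-1}$. For the appropriate sign we have $\ch(t)=(2\pi i)^{m-1}J(s)^{-1}e$, and Lemma \ref{lem:beta} gives the formula.
\end{proof}

One value of $\epsilon$ occurs for infinitely many $m$. We use only those $m$, and we fix the sign of $u$ once and for all so that $s_i=-\lambda_i/u$. The product in Proposition \ref{prop:torus} is then the Gamma class of $X_P$.

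\subsection{The universal case}

\begin{proof}[Proof of Theorem \ref{thm:local}]
By Proposition \ref{prop:natural} we may assume that $X=X_P$ is a universal model, with base $B$. As $B$ has only even cells and $\pi_{\mathrm{odd}}KU=0$, the local system $\tau^{\Kt}$ has some generator $t_0$. Write $\ch(t_0)=g\,e$. It suffices to show that $g/\wG_X=\ch(w)$ for some $w\in K^0(B)$. Such a $w$ has rank $\pm1$, so it is a unit, and $t=w^{-1}t_0$ is the required generator.

Let $B'$ be a Euclidean regular neighbourhood of a finite complex homotopy equivalent to the flag bundle $P/T$. It has a map $q:B'\to B$ and a tautological $T$-bundle $P'$. Proposition \ref{prop:natural} identifies $\tau_{X_{P'}}$ with $q^*\tau_X$. The generator $q^*t_0$ differs from that of Proposition \ref{prop:torus} by a unit, so
\[
q^*(g/\wG_X)=\pm\exp(-\ell(s))\,\ch(v)
\]
for some $v\in K^0(B')$ of rank one. The left side has no component in $H^2$, since $H^2(B)=0$. Hence $\ell(s)$ equals the component of $\ch(v)$ in $H^2$, and so $\exp(\ell(s))=\ch(\det v)$. It follows that $q^*(g/\wG_X)\in\ch\,K^0(B')$.

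Finally, $K^0(B')$ is a free $K^0(B)$-module with a basis containing $1$. The Chern characters of this basis form a basis for the even cohomology of $B'$ over that of $B$. Comparing coefficients of $1$ gives $g/\wG_X\in\ch\,K^0(B)$.
\end{proof}

This proof applies to every analytic exact symplectic manifold with an $SU$-structure.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Lambda\subset X\times\bR$ be any isotropic set. A generator of $\tau^E$, followed by $a_\Lambda$ and \eqref{eq:assembly}, gives an $R$-linear map
\[
\bH_c(\Lambda;R)[n]\simeq\bH_c(\Lambda;\tau^E)[n]\longrightarrow\bH_c(\Lambda;\cE_\Lambda)[n]\longrightarrow E(\cW_\Lambda(\Lambda)).
\]
Define $\at$ using $t$, and define $\ad$ using $e$. The last two arrows are natural in $E$, so $\ch(t)=\wG_X\, e$ gives
\[
\ch(\at(v))=\ad(\wG_X\cdot\ch(v))\qquad\text{for all }v\in K^*_c(\Lambda).
\]
If $\Lambda$ is the skeleton, then it is compact and homotopy equivalent to $X$, and we obtain the diagram. Taking $\Lambda$ to be a relative skeleton gives the version for pairs. The last assertion of the theorem follows by corestriction from a small smooth disk in $\Lambda$, on which $a_\Lambda(e)$ is plus or minus the fundamental class.
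\end{proof}

\begin{remark}
As a check, let $X=T^*M$ with $M$ closed and spin. Then $\wG_X=\prod\Gamma(1+\lambda_i/u)\Gamma(1-\lambda_i/u)$, where $\pm\lambda_i$ are the Chern roots of $TM\otimes\bC$. By the reflection formula this is the rescaled $\widehat A$-class of $M$. So Theorem \ref{thm:main} agrees with the formula $\widehat A(M)\cap[M]$ for the Chern character of the $K$-homology fundamental class, which was not used in the proof.
\end{remark}

\section{Applications}\label{sec:app}

\subsection{An index theorem}

\begin{proof}[Proof of Corollary \ref{cor:index}]
The composition $F_*\circ\ad$ is $\bC[u]$-linear and takes $H^j(X;\bC)$ to $HC^-_{n-j}(\bC)$. The target vanishes for $j<n$ and the source vanishes for $j>n$. So this composition is the pairing with a class in $H_n(X;\bC)$. By the last assertion of Theorem \ref{thm:main}, that class is $[F]$, with suitable orientations. Since $F_*\at(v)$ lies in $\Kt_0(\bC)=\bZ$ for $v\in K^n(X)$, we get
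\begin{equation}\label{eq:integral}
\langle\wG_X\cdot\ch(v),[F]\rangle\in\bZ .
\end{equation}

Write $\wG_X=\sum_j\gamma_ju^{-j}$, where the $\gamma_j\in H^{2j}(X;\bR)$ are real. For $x\in H^{n-2j}(X;\bQ)$, a nonzero integer multiple of $(2\pi i/u)^{-j}x$ is a Chern character. So \eqref{eq:integral} shows that $(2\pi i)^{-j}\langle\gamma_jx,[F]\rangle$ is rational. For odd $j$ this number is also imaginary, so $\gamma_j\cap[F]=0$.

Split the exponent in \eqref{eq:gamma} as $A_++A_-$, according to whether $j$ is even or odd. We have shown that $\exp(A_+)\sinh(A_-)\cap[F]=0$. Both $\exp(A_+)$ and the power series $\sinh(A_-)/A_-$ are invertible, so $A_-\cap[F]=0$. As $\zeta(2k+1)\ne0$, this proves (1).

It follows that $\wG_X$ may be replaced by $\exp(A_+)$ in \eqref{eq:integral}. By the reflection formula, $\exp(A_+)$ is the rescaled square root of $\widehat A(X)$, which equals $\Td(X)$ because $c_1(X)=0$. This proves (2).
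\end{proof}

\subsection{A categorical lattice involving $\zeta(3)$}

We now construct Example \ref{ex:zeta}. Let $m=3$, and let $B$ be the product of four $2$-tori, with area classes $a_1,\dots,a_4$. Let $P$ be the $T$-bundle with $\lambda_1=a_1+a_2+a_3$ and $\lambda_2=a_4$. The set $\Lambda=P\times_TL$ of Section \ref{sec:HL} is the relative skeleton of $X_P$ stopped at a Legendrian copy of $P$. By Lemma \ref{lem:family}, its category $\operatorname{colim}_B\cC$ consists of the perfect modules over
\[
\bC[\pi_1P]/(\kappa_1x_1+\kappa_2x_2-1).
\]
This is a family of quantum tori over the pair of pants.

\begin{proposition}
For $E=\Kt$ and $E=HP$, the map $\bH_c(\Lambda;\tau)[n]\to E(\cW_\Lambda(\Lambda))$ is an equivalence. Multiplication by $\ch_3(X_P)$ is nonzero on $H^2_c(\Lambda;\bQ)$.
\end{proposition}

\begin{proof}
Both invariants are $\mathbf A^1$-homotopy invariant. They therefore commute with colimits of categories indexed by a circle \cite{Ta,KK}, and by iteration with colimits indexed by a torus. In particular the left column of \eqref{eq:square} is an equivalence.

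The pair $(\Tv,\Pi)$ has the homology of a $2$-sphere relative to a point, so $E(\Tv,\Pi)$ is free of rank one. The proof of Proposition \ref{prop:torus} shows that $\Phi\theta$ is an equivalence, and hence so is $\theta$. Thus the right column of \eqref{eq:square} is an equivalence too. Taking the colimit over the torus $B$ proves the first statement.

We have $H_c^*(\Lambda)=H^*(B,P)$. The class $\lambda_1$ vanishes on $P$, so it lifts to some $x\in H^2(B,P)$. Now $\ch_3(X_P)=\frac12\lambda_1\lambda_2\lambda_3$ and $\lambda_2^2=0$. So the image of $\ch_3(X_P)\,x$ in $H^8(B)$ is $-\frac12\lambda_1^3\lambda_2=-3a_1a_2a_3a_4$, which is nonzero.
\end{proof}

The categorical lattice of this pair is therefore its Gamma lattice. Its rational span contains $\wG_{X_P}\,x$, whose component in $H^8_c(\Lambda)$ is $-2\zeta(3)\,\ch_3(X_P)\,x\,u^{-3}$. This is a nonzero imaginary multiple of the rational class $(2\pi i/u)^3\,\ch_3(X_P)\,x$. Hence $\wG_{X_P}\,x$ lies outside the real span of the classical lattice.

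\begin{question}
For which Weinstein manifolds is $\ad$ injective after inverting $u$? For these, $HP_*(\cW(X))$ contains the whole Gamma lattice, and with it every rational obstruction of \cite{AGLW} to an arboreal skeleton.
\end{question}

\end{document}
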